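# Graham varieties and the quasi-BPS category of the commuting stack

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex reductive group, we decompose the quasi-BPS category of the commuting stack into blocks indexed by Lusztig's cuspidal data. We find a generator of each block and compute its Ext algebra. As an application, all Koszul homology modules of the equations $[x,y]=0$ are Cohen–Macaulay. The main tool is a version of Graham's variety for an arbitrary grading of the Lie algebra.

## 1. Introduction

Let $G$ be a connected complex reductive group, with Lie algebra $\mathfrak g$, maximal torus $T$, roots $\Phi$ and Weyl group $W$. Let
$$\mathscr C_G=\{(x,y)\in\mathfrak g^2:[x,y]=0\}/G$$
be the derived commuting stack. Its *quasi-BPS category* $\mathbb T_G\subset D^b(\mathscr C_G)$ consists of the complexes whose direct image on $\mathfrak g^2$ is generated by bundles $E\otimes\mathcal O$, where $E$ is a representation with weights in
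$$\nabla=\operatorname{conv}(W\cdot 2\rho).$$
Such categories are the pieces of semiorthogonal decompositions of $D^b(\mathscr C_G)$ [PT1, BPT]. The problem is to describe the pieces themselves.

The category $\mathbb T(N)_w$ of Pădurariu and Toda, which arises in the Donaldson–Thomas theory of $\mathbb C^3$, is the summand of $\mathbb T_{SL_N\times\mathbb C^*}$ on which the centre of $SL_N$ acts by $\zeta\mapsto\zeta^w$.

### Previous results

- Pădurariu and Toda computed the localized equivariant K-theory of $\mathbb T(N)_w$ and proved a support lemma [PT1, PT2]. For coprime $d,v$ they predicted $\mathbb T(d)_v\simeq\mathbb T(1)_0$. They also conjectured that the primitive integral K-theory of $\mathbb T(nd)_{nv}$ is free of rank one [PT2, §1].
- Cautis, Pădurariu and Toda have announced in lectures a computation of the categories for $GL_N$ [CPT]. I have not seen a text.
- Bertoloni Meli and Koshikawa [BK] established a coherent generalized Springer theory for stacks of $L$-parameters and for cotangent stacks of Vogan varieties, which have finitely many orbits. Gunningham [Gu] proved a block decomposition for $D$-modules on $\mathfrak g/G$.
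- Ginzburg [Gi] used Hodge modules to prove that the normalized commuting variety is Cohen–Macaulay. Related Hodge-theoretic sheaves in type A appear in [Ma, BLM]. Sempliner and Yang [SY] proved that the commuting scheme itself is normal and Cohen–Macaulay.

### Results

A *cuspidal datum* $c=(L,O,\mathcal L)$ is a Levi subgroup with a cuspidal local system on one of its nilpotent orbits [L1]. Let $\mathfrak z$ be the centre of $\mathfrak l$, and put $W_L=N_G(L)/L$. Let $\mathcal H_c$ be the associated graded of the Hodge module $\mathrm{IC}(O,\mathcal L)$ on $[\mathfrak l,\mathfrak l]$. Choose a parabolic $P$ with Levi $L$, and use the maps $\mathscr C_L\xleftarrow{q}\mathscr C_P\xrightarrow{p}\mathscr C_G$ to define
$$\mathcal M_c=\mathcal H_c\boxtimes\mathcal O_{\mathfrak z^2},\qquad \mathcal R_c=p_*q^*\mathcal M_c .$$
We write $\operatorname{Ext}$ for the sum of all Ext groups, and $\langle\mathcal R\rangle$ for the thick subcategory generated by $\mathcal R$.

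**Theorem A.** *The object $\mathcal R_c$ is independent of $P$. There is an orthogonal decomposition over conjugacy classes of cuspidal data,*
$$\mathbb T_G=\bigoplus_c\langle\mathcal R_c\rangle,\qquad\text{and}\qquad \operatorname{Ext}(\mathcal R_c,\mathcal R_c)\cong\mathcal O(\mathfrak z^3)\rtimes W_L .$$
*Linear functions on the three copies of $\mathfrak z$ have degrees $0,0,2$.*

*The same holds equivariantly for the scaling torus $\Gamma$ of §2, allowing twists by characters. The equivariant Grothendieck group is free over the representation ring $R(\Gamma)$. It has a basis indexed by the irreducible equivariant local systems on nilpotent orbits of $G$.*

**Corollary B.** *Let $\gcd(d,v)=1$. Then $\mathbb T(d)_v\simeq\mathbb T(1)_0$, with or without torus equivariance. For every $n$, the primitive part of the equivariant K-theory of $\mathbb T(nd)_{nv}$ is free of rank one.*

**Corollary C.** *For every reductive $\mathfrak g$, the $i$-th Koszul homology of the equations $[x,y]=0$ is $(\mathcal R\otimes\wedge^i\mathfrak t)^W$, where $\mathcal R=\mathcal R_{(T,0,\mathbb C)}$. For $0\le i\le\operatorname{rk}\mathfrak g$ it is a maximal Cohen–Macaulay module on the commuting scheme.*

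To my knowledge, Theorem A is new outside type A and Corollary C is new for $i>0$. The case $i=0$ recovers the Cohen–Macaulay theorem of [SY] for complex Lie algebras. The type A statements may overlap with [CPT], and I claim no priority over that announcement. I do not claim that the dg endomorphism algebra of $\mathcal R_c$ is formal when $L\ne G$.

### Method

Graham's variety [Gr] is obtained by taking a ramified toric cover of $\mathfrak n/[\mathfrak n,\mathfrak n]$, pulling it back to $\mathfrak n$, and inducing to $G$. Russell's idea [R] is to apply the decomposition theorem to this variety, and so reach local systems that the Springer resolution misses.

We make the same construction for an arbitrary grading and pass to associated gradeds of Hodge modules. An extremal weight of an object of $\mathbb T_G$ selects a grading, and the Graham variety of that grading detects the object (§4). The use of extremal weights follows [SV, PT2].

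## 2. Windows

### Factorizations

Let $V$ be a representation of a connected reductive group $H$. Put
$$X=V\oplus V^*\oplus\mathfrak h,\qquad f(x,y,z)=\langle y,zx\rangle,$$
with linear functions on $\mathfrak h$ in degree 2. Let $\mathrm{MF}(V,H)$ be the category of equivariant graded matrix factorizations of $f$.

Koszul duality [Hi] identifies $\mathrm{MF}(V,H)$ with $D^b(T^*(V/H))$. Restriction to $z=0$ corresponds to direct image to $V\oplus V^*$. We transport the standard t-structure and call the objects of its heart *sheaves*. Fix an invariant form on $\mathfrak g$ that is rational and positive definite on cocharacters. Then $\mathrm{MF}(\mathfrak g,G)=D^b(\mathscr C_G)$.

The *support* of a factorization is the set of zeros of $f$ at which its fibre is not acyclic. It is a closed subset of the critical locus.

The torus $\Gamma=(\mathbb C^*)^2$ acts by $(s^{-2}x,s^2ty,t^{-1}z)$. Cocharacters may be rational, and $\sigma$ denotes the cocharacter of $\Gamma$ with weights $(-1,1,0)$. We call $\Gamma$-equivariant objects *homogeneous*. Their supports are stable under scaling $x,y,z$ separately.

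The cohomological grading and $\Gamma$ together give a positive grading of $\mathcal O(X)$. So a homogeneous object has a minimal model
$$\mathcal F=E(\mathcal F)\otimes\mathcal O(X),\qquad E(\mathcal F)=H^*(\mathcal F|_0).$$

Let $\nabla_V$ be the convex hull of the weights of $\wedge^\bullet V^*$, so that $\nabla_{\mathfrak g}=\nabla$. The category $\mathbb T_G$ is generated by the factorizations $E\otimes\mathcal O(X)$ with weights of $E$ in $\nabla$ [PT3, Lemma 2.6]. A homogeneous $\mathcal F\in\mathbb T_G$ is *strict* if the weights of $E(\mathcal F)$ lie in the relative interior of $\nabla$.

### Induction

Let $\lambda$ be a cocharacter of $T$ with eigenspaces $\mathfrak g_a$. Put $\mathfrak l=\mathfrak g_0$, $\mathfrak p=\mathfrak g_{\ge0}$ and $\mathfrak u=\mathfrak g_{>0}$. Let $\xi=\lambda+e\sigma$ with $e\in\{0,1\}$. Its fixed and attracting subspaces in $\mathfrak g^3$ are
$$X_0=\mathfrak g_e\oplus\mathfrak g_{-e}\oplus\mathfrak l,\qquad X_+=\mathfrak g_{\ge e}\oplus\mathfrak g_{\ge-e}\oplus\mathfrak p .$$
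Let $\delta=\det\mathfrak g_{>e}$, taken in the first copy of $\mathfrak g$. Define $I_\xi:\mathrm{MF}(\mathfrak g_e,L)\to\mathrm{MF}(\mathfrak g,G)$ by
$$I_\xi\mathcal M=R\mathrm{Ind}_P^G\bigl(\mathcal O(X_+)\otimes_{\mathcal O(X_0)}\mathcal M\otimes\delta^{-1}\bigr).$$
For $e=0$ this is $p_*q^*$ up to shift and $\Gamma$-twist. Indeed, the Koszul complex $\wedge^\bullet\mathfrak u^*\otimes\mathcal O(\mathfrak g)$ resolves $\det\mathfrak u^*\otimes\mathcal O(\mathfrak p)$.

For homogeneous $\mathcal F$, let $r^m_\xi\mathcal F$ be the summand of $\mathcal F|_{X_0}\otimes\delta$ of $\xi$-weight $m$.

**Lemma 1.** *Suppose the $\xi$-weights of $E(\mathcal F)\otimes\delta$ are at least $m$, and $\xi$ acts on $\mathcal M$ with weight $m$. Then $\operatorname{Ext}(r_\xi^m\mathcal F,\mathcal M)$ is a direct summand of $\operatorname{Ext}(\mathcal F,I_\xi\mathcal M)$. They are equal if $e=0$.*

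*Proof.* The second group is computed by the $L$-invariants in the Chevalley–Eilenberg complex
$$\wedge^\bullet\mathfrak u^*\otimes E(\mathcal F)^*\otimes\delta^{-1}\otimes\mathcal O(X_+)\otimes_{\mathcal O(X_0)}\mathcal M .$$
All its $\xi$-weights are at most zero, and the weight zero part computes the first group. If $e=0$, all $L$-invariants have weight zero. ∎

If $e=1$, any $\mathcal M$ can be given $\xi$-weight $m$, because $\xi$ acts trivially on $X_0$.

If $\xi=\mu$ is a cocharacter of $T$ and $\mathcal F\in\mathbb T_G$, the lemma applies with $m=0$. We then write $r_\mu=r_\mu^0$. The $\mu$-minimal face of $\nabla$ is $\nabla_{\mathfrak l}-\delta$, so $r_\mu\mathcal F\in\mathbb T_L$. The object $\mathcal F$ is strict exactly when $r_\mu\mathcal F=0$ for all noncentral $\mu$.

### Width

For a representation $U$ of a one-parameter group $\xi$, let $|U|_\xi$ be the sum of the absolute values of its weights. Let $\operatorname{width}_\xi U$ be its largest weight minus its smallest.

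**Lemma 2.** *Let $\mathcal F=E\otimes\mathcal O(X)$ be $\xi$-equivariant, $a\in\operatorname{supp}\mathcal F$ a fixed point, and $U\subset X$ a stable subspace. Suppose $f$ vanishes on $a+U$ and $a$ is isolated in $(a+U)\cap\operatorname{supp}\mathcal F$. Then $\operatorname{width}_\xi E\ge|U|_\xi$.*

*Proof.* Discard the zero weight space of $U$. The restriction $\mathcal F|_{a+U}$ is a $\mathbb Z/2$-graded complex, and its cohomology has a finite-dimensional stalk $M$ at $a$. The Koszul resolution of $a$ gives a spectral sequence from $M\otimes\wedge^\bullet U^*$ to $H^*(\mathcal F|_a)$. In particular $M\neq0$.

The largest weight of $M\otimes\wedge^\bullet U^*$ occurs in a single exterior degree, so it survives. So does the smallest. Both are therefore weights of $E$. ∎

**Lemma 3.** *Let $0\neq\mathcal F\in\mathrm{MF}(V,H)$ be homogeneous. Suppose its support projects to finitely many orbits in $V$, and let $Hx$ be one of maximal dimension. Let $\xi$ be a cocharacter of $H$ plus a multiple of $\sigma$, fixing $x$. Then*
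$$\operatorname{width}_\xi E(\mathcal F)\ge|V|_\xi .$$
*If $V=\mathfrak h$ and the support lies in $[\mathfrak h,\mathfrak h]^2\times\mathfrak h$, the bound improves to $|V|_\xi+|\mathfrak z(\mathfrak h)|_\xi$.*

*Proof.* Choose a stable complement $N$ to $\mathfrak hx$ in $V$. Take $a=(x,0,0)$ and $U=N\oplus N^\perp\oplus0$, so that $|U|_\xi=|V|_\xi$. A point $(x+n,y,0)$ of $a+U$ that is near $a$ and in the support has $n=0$, by transversality. Since it is critical, $y\in N^\perp\cap(\mathfrak hx)^\perp=0$. So Lemma 2 applies.

For the second claim, choose $N\supset\mathfrak z(\mathfrak h)$ and replace $N^\perp$ by $N^\perp\oplus\mathfrak z(\mathfrak h)$. ∎

### Generation

**Lemma 4.** *Let $\mathcal D$ be a thick subcategory of homogeneous objects, stable under twists, and let $\mathcal R\in\mathcal D$. Suppose $A=\operatorname{Ext}(\mathcal R,\mathcal R)$ has finite global dimension, and $\operatorname{Ext}(\mathcal F,\mathcal R)\ne0$ for all $0\ne\mathcal F\in\mathcal D$. Then every object of $\mathcal D$ is an iterated extension of shifted and twisted summands of $\mathcal R$.*

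*Proof.* Both $A$ and $\operatorname{Ext}(\mathcal F,\mathcal R)$ are finite over $\mathcal O(X)^G$. Generators of this $A$-module give a map from $\mathcal F$ to a sum of shifts and twists of $\mathcal R$. The module attached to its cone is the first syzygy.

After finitely many steps the module is projective. There is then a map to a sum of summands of $\mathcal R$ that induces an isomorphism on $\operatorname{Ext}(-,\mathcal R)$. Its cone is zero by hypothesis. ∎

**Lemma 5.** *Homogeneous objects generate $\mathbb T_G$ as a thick subcategory.*

*Proof.* Let $M$ be a sheaf, and let $M'=\mathrm{pr}_*\mathrm{act}^*M$ be its quasi-coherent $\Gamma$-equivariant average. The Koszul complex of $1\in\Gamma$ resolves $M$ by finite sums of copies of $M'$. This resolution is a filtered union of subcomplexes with homogeneous coherent terms. By coherence, $M$ is a retract of one of them. So homogeneous objects generate $D^b(\mathscr C_G)$.

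Let $\mathcal P$ be the sum of the bundles $E\otimes\mathcal O(X)$ over irreducible $E$ with weights in $\nabla$. The ring $\Lambda=\operatorname{End}_G\mathcal P$ has finite global dimension [SV, §1.6]. Hence $\mathcal P\otimes^L_\Lambda\operatorname{Hom}_G(\mathcal P,-)$ projects $\mathrm{MF}(\mathfrak g,G)$ onto $\mathbb T_G$. This projection preserves homogeneity. ∎

## 3. Factorizations from projective maps

Call $\pi:Y\to V$ *admissible* if $Y$ is a smooth $H\times\mathbb C^*$-variety and $\pi$ is projective and equivariant. Here $s\in\mathbb C^*$ acts on $V$ by $s^{-2}$. Define
$$\mathcal C(Y)=R\pi_*\Bigl(\Omega_Y^\bullet\otimes\mathcal O(V^*\times\mathfrak h),\ \ d\langle y,\pi\rangle\wedge{}+\iota_z\Bigr),$$
where $\iota_z$ is contraction with the vector field of $z$. The differential squares to $f$. The object is homogeneous, with $t$ acting on $\Omega^j_Y$ by $t^j$.

**Lemma 6.** *The weights of $E(\mathcal C(Y))$ lie in $\nabla_V$. This holds for a maximal torus of $H\times\mathbb C^*$.*

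*Proof.* The fibre at $0$ is $\bigoplus_jR\Gamma(Y,\Omega_Y^j\otimes\wedge^\bullet V^*)[-j]$, with the Koszul differential of $\pi$. Fix a cocharacter $\xi$, and let $Z$ be the preimage of its attracting subspace in $V$. The Koszul complex is exact off $Z$. So it suffices to show that $H_Z^*(Y,\Omega_Y^j)$ has $\xi$-weights at most zero.

By properness, $Z$ is filtered by the Białynicki-Birula cells $S$ of $Y$. Local cohomology along $S$ is built from the groups
$$H^*(S,\Omega^j_Y\otimes\det N_S\otimes\operatorname{Sym}N_S).$$
The cell is affine over its fixed locus, with functions of weights at most zero. On the fixed locus $N_S$ has negative weights, and the positive weights of $\Omega^1_Y$ are exactly those of $N_S^*$. So all weights are at most zero. ∎

In the notation of §2, an admissible $Y\to\mathfrak g_e$ for $L$ gives an admissible variety for $G$:
$$\widetilde Y=G\times^P(Y\times_{\mathfrak g_e}\mathfrak g_{\ge e})\longrightarrow\mathfrak g .$$

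**Lemma 7.** *$\mathcal C(\widetilde Y)\cong I_\xi\,\mathcal C(Y)$ up to shift and twist.*

*Proof.* Work $P$-equivariantly on $Y'=Y\times_{\mathfrak g_e}\mathfrak g_{\ge e}$.

First restrict forms from $\widetilde Y$ to $Y'$, and restrict $z$ to $\mathfrak p$. This is a map of factorizations. It is a quasi-isomorphism, because the conormal forms $\wedge^\bullet(\mathfrak g/\mathfrak p)^*$ with $\iota_z$ form the Koszul resolution of $\mathfrak p\subset\mathfrak g$.

Next project to forms of top degree along $Y'\to Y$, and restrict $y$ to $\mathfrak g_{>e}^\perp=\mathfrak g_{\ge-e}$. This is again a quasi-isomorphism, because the vertical part of $d\langle y,\pi\rangle$ is the regular section $y|_{\mathfrak g_{>e}}$. What remains is the pullback of $\mathcal C(Y)$ to $X_+$, tensored with $\delta^{-1}$. ∎

Let $\mathcal L$ be an irreducible equivariant local system on a nilpotent orbit $O$. It has finite monodromy, so $\mathrm{IC}(O,\mathcal L)$ is a complex Hodge module. Let $\mathcal H(O,\mathcal L)$ be the associated graded of its filtered right $D$-module. This is a sheaf on $\mathscr C_G$.

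**Lemma 8.** *Let $Y\to\mathfrak g$ be admissible, with image in the nilpotent cone. Then $\mathcal C(Y)$ is a direct sum of shifts and Tate twists of sheaves $\mathcal H(O,\mathcal L)$. The summands match those of $\pi_+\omega_Y$.*

*Proof.* Up to shift, $\mathcal C(Y)|_{z=0}$ is the associated graded of the filtered direct image $\pi_+\omega_Y$; this is Laumon's formula. By Saito's strictness theorem [Sa], its cohomology sheaves are $\operatorname{gr}H^i\pi_+\omega_Y$. These decompose as claimed, by the decomposition by strict support. Here we use that a polarizable variation with finite monodromy is constant on a finite cover.

It remains to split the complex. Take an equivariant relatively ample line bundle, with Atiyah extension $0\to\Omega_Y^1\to\mathcal A\to\mathcal O_Y\to0$. The linearization extends $\iota_z$ to $\mathcal A$. So
$$0\to\Omega^\bullet_Y\to\wedge^\bullet\mathcal A\to\Omega_Y^{\bullet-1}\to0$$
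is an exact sequence of factorizations. Its boundary map $\mathcal C(Y)\to\mathcal C(Y)[2]$ induces the Lefschetz operator on cohomology sheaves. Relative hard Lefschetz [Sa] and Deligne's criterion [D] give a splitting, which can be averaged over $\Gamma$. ∎

For $x\in O$, take an equivariant resolution of the normalization of $\overline O$ in the cover $G/G_x^\circ$. It is admissible, with $\mathbb C^*$ acting through a Jacobson–Morozov cocharacter. Thus every $\mathcal H(O,\mathcal L)$ is a summand of some $\mathcal C(Y)$. In particular it is homogeneous, satisfies the bound of Lemma 6, and lies in $\mathbb T_G$.

## 4. Graham varieties detect every object

**Proposition 9.** *If $0\ne\mathcal F\in\mathbb T_G$ is homogeneous, then $\operatorname{Ext}(\mathcal F,\mathcal H(O,\mathcal L))\neq0$ for some $(O,\mathcal L)$.*

Steps 2 and 3 below take place on a Vogan variety and are close to results of [BK]. We prove what we need directly.

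*Proof.* **Step 1: choosing a grading.** For each weight $(\nu,k)$ of $E(\mathcal F)$ under $T$ and $\sigma$, put
$$\varphi_{\nu,k}(\lambda)=\nu(\lambda)+k+\sum_{\alpha\in\Phi}(\alpha(\lambda)-1)_+,\qquad a_+=\max(a,0).$$
These numbers are the weights of $E(\mathcal F)\otimes\delta$ for $\xi=\lambda+\sigma$. Since $\nu\in\nabla$, we have $\nu(\lambda)+\sum\alpha(\lambda)_+\ge0$. So these piecewise linear functions are bounded below, and their overall minimum $m$ is attained at a rational $\lambda$.

Write $\Phi_a=\{\alpha:\alpha(\lambda)=a\}$. Among all rational minimizers, choose $\lambda$ with $|\Phi_0\cup\Phi_1|$ smallest. Put $V=\mathfrak g_1$ and
$$\mathcal K=r^m_\xi\mathcal F\in\mathrm{MF}(V,L).$$
Then $\mathcal K\neq0$.

Let $\kappa$ be a weight of $E(\mathcal K)$. Moving $\lambda$ to $\lambda+\varepsilon\mu$, with $\varepsilon>0$ small, changes the corresponding $\varphi$ by $\varepsilon$ times
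$$\kappa(\mu)+\sum_{\alpha\in\Phi_1}\alpha(\mu)_+ .$$
This number is nonnegative. By the choice of $\lambda$, it is positive unless $\mu$ kills $\Phi_0\cup\Phi_1$.

Let $S\subset T$ be the subtorus killed by these roots, and put $\bar L=L/S$. Then $S$ acts trivially on $X_0$ and on $\mathcal K$. For every nonzero cocharacter $\mu$ of $\bar L$,

$(*)$ the $\mu$-weights of $E(\mathcal K)$ lie strictly between the extreme $\mu$-weights of $\wedge^\bullet V^*$.

**Step 2: the cover.** The group $L$ has finitely many orbits on $V$ (Richardson, Vinberg). Choose $x$ as in Lemma 3 for $\mathcal K$. By $(*)$, the stabilizer $\bar L_x$ contains no nontrivial torus.

Complete $x$ to a graded $\mathfrak{sl}_2$-triple with neutral element $h\in\mathfrak l$. The cocharacter $h/2-\lambda$ fixes $x$, so it lies in $\mathfrak s$. Thus $h$ acts by $0$ on $\mathfrak l$ and by $2$ on $V$. By $\mathfrak{sl}_2$-theory, $[\mathfrak l,x]=V$ and $\mathfrak l_x$ is reductive. Hence $V^\circ=Lx$ is open and $\bar L_x$ is finite.

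Let $\widetilde V$ be the normalization of $V$ in the cover $\bar L\to V^\circ$. For the principal grading of a simply connected group, $\widetilde V$ is Graham's toric variety, and
$$G\times^P(\widetilde V\times_V\mathfrak g_{\ge1})$$
is the variety studied in [R]. Let $Y\to\widetilde V$ be an equivariant resolution that is an isomorphism over $V^\circ$. It is admissible, with $\mathbb C^*$ acting through $-h$.

**Step 3: $\operatorname{Ext}(\mathcal K,\mathcal C(Y))\neq0$.** The element $h$ is central in $\mathfrak l$ and orthogonal to $\mathfrak s$. So $(h,-)$ is a rational character of $\bar L$. We use it to define semistability on $X_0$.

Let $(x',y,z)$ be a critical point with $x'\notin V^\circ$, and let $h'$ be the neutral element of a graded triple for $x'$. Then $\mu=h'-h$ is nonzero, since otherwise $x'$ would have an open orbit. It centralizes the triple of $x'$, so $(\mu,h')=0$ and $(h,\mu)=-(\mu,\mu)<0$. Since $y$ and $z$ commute with $x'$, their $h'$-weights are nonnegative. Hence $(x',y,z)$ has nonnegative $\mu$-weights, and it is unstable.

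The quantization theorem [Te; HL, Theorem 3.29] says that
$$R\Gamma(X_0,E\otimes\mathcal O)^{\bar L}=R\Gamma(X_0^{ss},E\otimes\mathcal O)^{\bar L}$$
under the following condition. For each unstable Kempf–Ness stratum, with cocharacter $\mu$, the $\mu$-weights of $E$ must be less than the weight of the determinant of the conormal bundle. For $X_0=V\oplus V^*\oplus\mathfrak l$ that weight is $|V|_\mu$.

By $(*)$ and Lemma 6, the condition holds for $E(\mathcal K)^*\otimes E(\mathcal C(Y))$ and for $E(\mathcal K)^*\otimes E(\mathcal K)$. Since $\operatorname{Ext}(\mathcal K,\mathcal K)\ne0$, some critical point is semistable. The critical points over $V^\circ$ form $V^\circ\times0\times\mathfrak s$, so all of them are semistable.

Factorizations are locally contractible off the critical locus. Therefore $\operatorname{Ext}(\mathcal K,\mathcal C(Y))$ can be computed over $V^\circ$. There, the part of the category on which $S$ acts trivially consists of the $\bar L_x$-equivariant perfect dg modules over $\mathcal O(\mathfrak s)$. The object $\mathcal K$ restricts to a nonzero module, and $\mathcal C(Y)$ restricts to a shift of $\mathbb C[\bar L_x]\otimes\mathcal O(\mathfrak s)$. Because this contains the regular representation, the Ext group is nonzero.

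**Step 4.** Lemmas 1 and 7 give $\operatorname{Ext}(\mathcal F,\mathcal C(\widetilde Y))\ne0$. Now apply Lemma 8. ∎

## 5. Cuspidal objects

We use three facts about cuspidal pairs.

- A noncuspidal $\mathrm{IC}(O,\mathcal L)$ is a summand of the parabolic induction of such a sheaf from a proper Levi subgroup [L1].
- For semisimple $G$, a cuspidal $\mathrm{IC}(O,\mathcal L)$ has Fourier transform supported on the nilpotent cone. So its characteristic variety consists of pairs of nilpotent elements [L2, Mi].
- For a cuspidal datum $(L,O,\mathcal L)$, the group $N_G(L)$ preserves $O$, and $\mathcal L$ admits an $N_G(L)$-equivariant structure [L1, Theorem 9.2].

**Proposition 10.** *Let $G$ be semisimple, and let $c,c'$ be cuspidal pairs for $G$. Then $\mathcal H_c$ is strict. The group $\operatorname{Ext}(\mathcal H_c,\mathcal H_{c'})$ is $\mathbb C$ if $c=c'$ and zero otherwise.*

*Proof.* **Strictness.** Suppose $r_\mu\mathcal H_c\ne0$, where $\mu$ has centralizer $L$. On the support of this object, $x$ and $y$ are nilpotent. Choose $x$ as in Lemma 3, with neutral element $h\in\mathfrak l$, and put $\xi=h/2+\sigma$. Lemma 3, and Lemma 6 restricted to the $\mu$-minimal face, give
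$$|\mathfrak l|_\xi+\dim\mathfrak z(\mathfrak l)\le\operatorname{width}_\xi E(r_\mu\mathcal H_c)\le|\mathfrak l|_\xi .$$
Hence $L=G$.

**Finiteness.** We claim that a strict object is supported on the null cone of $X=\mathfrak g^3$. Its support is a closed invariant set of commuting triples. If the claim fails, it therefore contains a nonzero point $a=(x,y,z)\in\mathfrak t^3$. By the cyclic symmetry of $f$, assume $x\neq0$.

Choose $\mu$ with the same centralizer $\mathfrak l$ as $x$. Lemma 2 with $U=0\oplus\mathfrak l^\perp\oplus0$ gives width at least $|\mathfrak g|_\mu$, which contradicts strictness. So Ext groups between strict objects are finite-dimensional.

**Duality.** Put $Q=\mathcal O(X)^G$ and $M(E)=(E\otimes\mathcal O(X))^G$, for representations $E$ of the adjoint group.

Triples that generate $\mathfrak g$ are stable and have trivial stabilizer in the adjoint group. Their complement has codimension at least two. Indeed, a generic pair generates $\mathfrak g$, so the equation of a divisor in the complement would be independent of each of $x,y,z$. Comparing reflexive modules over this open set gives
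$$\operatorname{Hom}_Q(M(E),\omega_Q)=M(E^*)\otimes\det X^* .$$

By Van den Bergh's theorem [V; SV, §4.4], $M(E)$ is Cohen–Macaulay if, for each highest weight $\chi$ of $E^*$, the weight $\chi+2\rho$ is interior to $\nabla_X=3\nabla$. This covers $E=E(\mathcal F)^*\otimes E(\mathcal F')$ for strict $\mathcal F,\mathcal F'$.

Now apply local duality to the complex $M(E)$, which has finite-dimensional cohomology. Both $\dim Q$ and the degree of $\det X^*$ equal $2\dim\mathfrak g$, so the shifts cancel:
$$\operatorname{Ext}^i(\mathcal F,\mathcal F')^*\cong\operatorname{Ext}^{-i}(\mathcal F',\mathcal F).$$
Sheaves have no negative Ext groups. Hence $\operatorname{Ext}^i(\mathcal H_c,\mathcal H_{c'})=0$ for all $i\ne0$.

**Degree zero.** Let $N,N'$ be the Rees modules of the two Hodge modules, with parameter $\hbar$. Let $\phi:\mathcal H_c\to\mathcal H_{c'}$ be homogeneous for the Hodge grading. Suppose $\phi$ has been lifted to $N\to N'/\hbar^k$.

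Pulling back $N'/\hbar^{k+1}$ gives an extension $J$ of $N$ by $\mathcal H_{c'}$. Since $N$ has no $\hbar$-torsion, $J/\hbar$ is an extension of $\mathcal H_c$ by $\mathcal H_{c'}$. It is a sheaf on $\mathscr C_G$, because the quantum moment map acts on $J$ as $\hbar$ times the action of $\mathfrak g$. This extension splits, since $\operatorname{Ext}^1=0$. So $J$ splits, and $\phi$ lifts modulo $\hbar^{k+1}$.

The grading of $N'$ is bounded below, so the lifts converge in each degree. Thus $\phi$ is induced by a map between simple $D$-modules. Schur's lemma finishes the proof. ∎

**Corollary 11.** *For reductive $G$, every strict object is a sum $\bigoplus_c\mathcal H_c\boxtimes C_c$ over the cuspidal pairs of $G$. Each $C_c$ is a minimal finite free dg module over $\mathcal O(\mathfrak z^3)$.*

*Proof.* By Lemmas 7 and 8, a noncuspidal $\mathcal H(O,\mathcal L)$ is a summand of a shift of some $I_\mu\mathcal C(Y)$ with $\mu$ noncentral. By Lemma 1, strict objects have no Ext to it. A cuspidal $\mathcal H(O,\mathcal L)$ is a Koszul complex on $\mathcal M_c$.

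So by Proposition 9, $\bigoplus\mathcal M_c$ detects all strict objects, and by Lemma 4 it generates them. The functor $(C_c)\mapsto\bigoplus\mathcal H_c\boxtimes C_c$ is fully faithful by Proposition 10. It is therefore an equivalence. ∎

## 6. Proof of Theorem A

**Lemma 12.** *Let $\mu,\mu'$ have centralizers $L,L'$, and let $\mathcal M\in\mathbb T_L$ be strict. Then $I_\mu\mathcal M\in\mathbb T_G$. Moreover $r_{\mu'}I_\mu\mathcal M=0$ unless $L$ is conjugate into $L'$. If $L'=L$, then*
$$\dim E(r_{\mu'}I_\mu\mathcal M)\le|W_L|\dim E(\mathcal M).$$

*Proof.* Choose positive roots making $\mu$ dominant, and replace $\mu'$ by its dominant conjugate. Let $B$ be the positive Borel subgroup.

Resolve $\mathfrak p^3\subset\mathfrak g^3$ by its Koszul complex. This shows that $E(I_\mu\mathcal M)$ is a subquotient of the sum of the $R^*\mathrm{Ind}_B^G(\nu)$, where
$$\nu=\kappa+\sum_{\alpha(\mu)>0}m_\alpha\alpha .$$
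Here $\kappa$ runs over the lowest weights of the constituents of $E(\mathcal M)$. The second term runs over the weights of $\det\mathfrak u^*\otimes(\wedge^\bullet\mathfrak u)^{\otimes3}$. Thus $m_\alpha\in\{-1,0,1,2\}$, and each of the values $-1$ and $2$ arises in only one way.

Since $\mathcal M$ is strict, we can write
$$\nu-\rho=\sum_{\alpha>0}t_\alpha\alpha,$$
with $|t_\alpha|<3/2$ for roots of $L$ and $t_\alpha=m_\alpha-1/2$ for the other roots.

By Bott's theorem, $\nu$ contributes at most one irreducible representation. Its lowest weight is $\kappa'=u(\nu-\rho)+\rho$ for some $u\in W$. Hence $\kappa'(\mu')\ge-2\rho(\mu')$ for every dominant $\mu'$. This proves $I_\mu\mathcal M\in\mathbb T_G$.

The representation contributes to $r_{\mu'}$ only when equality holds. Put $\mu''=u^{-1}\mu'$. Equality forces $\mu''$ to kill the roots of $L$, and forces $t_\alpha=-\frac32\operatorname{sign}\alpha(\mu'')$ whenever $\alpha(\mu'')\ne0$. The first condition says $uLu^{-1}\subset L'$.

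If the two Levi subgroups are conjugate, there are $|W_L|$ possibilities for $\mu''$. Each determines all the $m_\alpha\in\{-1,2\}$, and then $\nu-\kappa$ is a character of $L$. The contribution is the irreducible $L'$-module of lowest weight $\kappa'$. By Weyl's formula, it has the same dimension as the $L$-module of lowest weight $\kappa$. ∎

Write $\mathcal R_{c,\mu}$ for the object $\mathcal R_c$ formed with the parabolic of $\mu$.

**Nonconjugate Levi subgroups.** By Lemmas 1 and 12, for strict $\mathcal M,\mathcal M'$ we have $\operatorname{Ext}(I_\mu\mathcal M,I_{\mu'}\mathcal M')=0$ unless $L$ is conjugate into $L'$.

The relative canonical bundle of $G\times^P\mathfrak p^3\to\mathfrak g^3$ is $\delta^{-2}$. So $I_\mu$ commutes with duality up to shift. Duality preserves strictness, so the same vanishing holds unless $L'$ is conjugate into $L$. It remains to treat $L'=L$.

**The generic locus.** Let $U\subset\mathfrak z^2$ be the set of pairs with centralizer $\mathfrak l$. Its complement has codimension at least two.

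Invariant functions on $\mathfrak g^2$ act on $\mathcal R_{c,\mu}$ through their restrictions to $\mathfrak z^2$, since $\operatorname{End}\mathcal H_c=\mathbb C$. The map $\mathfrak z^2\to\mathfrak g^2/\!/G$ is finite, and $U$ is the preimage of an open set. So Ext groups localize over $U$.

Let $\mathscr C_L^\circ\subset\mathscr C_L$ be the open substack where $\operatorname{ad}x$ and $\operatorname{ad}y$ have no common kernel on $\mathfrak g/\mathfrak l$. There the Koszul complexes of these two operators on $\mathfrak u$ and on $\mathfrak g/\mathfrak l$ are exact. Consequently $q$ is an isomorphism over $\mathscr C_L^\circ$, and $p$ becomes the composite of étale maps
$$\mathscr C_L^\circ\xrightarrow{\ \varpi\ }\mathscr C_L^\circ/W_L\longrightarrow\mathscr C_G .$$

Two pairs with semisimple parts in $U$ can be conjugated to one another only by elements of $N_G(L)$. So, over our open set, the second map embeds the support of $\varpi_*\mathcal M_c$ as a closed substack. By étale excision it preserves Ext groups of objects with this support.

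Since $\mathcal M_c$ is $N_G(L)$-equivariant, we obtain
$$\operatorname{Ext}(\mathcal R_{c,\mu},\mathcal R_{c,\mu'})|_U\cong\operatorname{Ext}(\varpi_*\mathcal M_c,\varpi_*\mathcal M_c)|_U\cong\bigl(\mathcal O(\mathfrak z^3)\rtimes W_L\bigr)|_U .\tag{1}$$
These isomorphisms are compatible with composition.

**Freeness.** By Lemma 12, $r_{\mu'}\mathcal R_{c,\mu}$ is strict. Write it as $\bigoplus_{c'}\mathcal H_{c'}\boxtimes C_{c'}$, using Corollary 11. Then
$$\operatorname{Ext}(\mathcal R_{c,\mu},\mathcal R_{c',\mu'})=H^*(C_{c'}^\vee)$$
up to shift, and Lemma 12 gives
$$\sum_{c'}\operatorname{rk}(C_{c'})\dim E(\mathcal H_{c'})\le|W_L|\dim E(\mathcal H_c).$$
By (1), $H^*(C_c^\vee)$ already has rank $|W_L|$. Hence $C_{c'}=0$ for $c'\ne c$, and $C_c$ has rank $|W_L|$ and zero differential.

This proves orthogonality. It also shows that $\operatorname{Ext}(\mathcal R_{c,\mu},\mathcal R_{c,\mu'})$ is free over $\mathcal O(\mathfrak z^3)$. So (1) extends across the complement of $U$, which gives the Ext algebra. The element $1$ gives an isomorphism $\mathcal R_{c,\mu}\cong\mathcal R_{c,\mu'}$.

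**Generation.** Let $0\ne\mathcal F\in\mathbb T_G$ be homogeneous. Choose a smallest face of $\nabla$ containing a weight of $E(\mathcal F)$, and let $\mu$ define that face. Then $r_\mu\mathcal F$ is nonzero and strict. By Corollary 11 and Lemma 1, $\operatorname{Ext}(\mathcal F,\mathcal R_c)\ne0$ for some $c$. Lemmas 4 and 5 now give generation, with and without $\Gamma$.

**K-theory.** By Lemma 4, the indecomposable summands of the $\mathcal R_c$ span the equivariant Grothendieck group. Put $\mathcal R'=\bigoplus_c\mathcal R_c$. The class of $\operatorname{Ext}(\mathcal F,\mathcal R')$ in the Grothendieck group of graded $\operatorname{Ext}(\mathcal R',\mathcal R')$-modules, with the shift acting by $-1$, is additive in $\mathcal F$. It sends these summands to the basis of indecomposable projectives, so they are independent.

The summands are indexed by $\bigsqcup_c\operatorname{Irr}W_L$. The generalized Springer correspondence [L1] identifies this set with the set of pairs $(O,\mathcal L)$. ∎

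## 7. The corollaries

*Proof of Corollary B.* The group $SL_{nd}$ has exactly one cuspidal datum with a given central character of order $d$. Its Levi subgroup is $S(GL_d^n)$, with $W_L=S_n$ [L1]. So $\mathbb T(nd)_{nv}$ is a single block, with Ext algebra $\mathcal O(\mathbb C^{3n})\rtimes S_n$.

For $n=1$, the functor $C\mapsto\mathcal H_c\boxtimes C$ is the required equivalence from $\mathbb T(1)_0$. The torus of [PT2] is the quotient of $\Gamma$ by the kernel of its action. After a twist, $\mathcal H_c$ is equivariant for that quotient.

For general $n$, Theorem A identifies the equivariant K-theory with $\mathbb K\otimes R(S_n)$, where $\mathbb K$ is the representation ring of the torus. The coproduct of [PT2] is given, up to twists, by the extreme-weight functors $r_\mu$ for two-block Levi subgroups. By Lemma 1 and transitivity of induction, it is restriction to the subgroups $S_a\times S_{n-a}$.

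A virtual character killed by all these restrictions is supported on the $n$-cycles. Such characters are the integer multiples of $\sum_i(-1)^i\wedge^i\mathbb C^{n-1}$. So the primitive part is free of rank one. ∎

*Proof of Corollary C.* By Lemma 7, the Koszul complex on $\mathcal R$ for the coordinates of the first copy of $\mathfrak t$ is a shift of $\mathcal C(G\times^B\mathfrak n)$. The Springer resolution is semismall, so this complex has a single cohomology sheaf. That sheaf is the associated graded of a Hodge module, hence Cohen–Macaulay of dimension $\dim\mathfrak g$ [Sa].

By graded Nakayama, $\mathcal R$ is a sheaf on which those coordinates form a regular sequence. So $\mathcal R$ is Cohen–Macaulay of dimension $\dim\mathfrak g+\operatorname{rk}\mathfrak g$, as in [Gi]. This is the dimension of the commuting scheme.

The structure complex $\mathcal O_{\mathscr C_G}$ has $E=\wedge^\bullet\mathfrak g^*$, so it lies in $\mathbb T_G$. For regular $\mu$, the object $r_\mu\mathcal O_{\mathscr C_G}$ is a shift of $\mathcal O_{\mathscr C_T}$. Lemma 1 gives
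$$\operatorname{Ext}(\mathcal O_{\mathscr C_G},\mathcal R)=\mathcal O(\mathfrak t^2)$$
in degree zero. The $W$-action is the natural one, as can be seen over $U$. Since $\mathcal O_{\mathscr C_G}$ is indecomposable, it lies in the block of $\mathcal R$.

This module has a Koszul resolution by the projectives $\mathcal O(\mathfrak t^3)\otimes\wedge^i\mathfrak t^*$, generated in degree $2i$. Run the proof of Lemma 4 with this resolution, and put $\mathcal R_i=(\mathcal R\otimes\wedge^i\mathfrak t)^W$. After shifting, we obtain triangles
$$\mathcal F_{i+1}\to\mathcal F_i\to\mathcal R_i[i],\qquad \mathcal F_0=\mathcal O_{\mathscr C_G},\qquad\mathcal F_{\operatorname{rk}\mathfrak g+1}=0 .$$
By descending induction, $\mathcal F_i$ lies in degrees at most $-i$. Hence $H^{-i}(\mathcal O_{\mathscr C_G})=\mathcal R_i$. This is a summand of a sum of copies of $\mathcal R$, so it is maximal Cohen–Macaulay. ∎
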